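\documentclass[11pt,reqno]{amsart}

\usepackage{amsmath, amsfonts, amsthm, amssymb}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{Remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Dv}{\operatorname{div}}
\newcommand{\Cu}{\operatorname{curl}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\ep}{\varepsilon}
\newcommand{\La}{\Lambda}
\newcommand{\D}{\Delta}
\newcommand{\f}{\frac}

\title[From Navier--Stokes--Maxwell to magnetohydrodynamics]
{The magnetohydrodynamic limit of three dimensional Navier--Stokes--Maxwell flows with finite energy initial data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Navier--Stokes--Maxwell equations, magnetohydrodynamics, Leray solution, effective viscous flux, non-relativistic limit}
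\subjclass[2020]{35Q35, 35Q61, 76W05, 35B25.}

\begin{document}

\begin{abstract}
Magnetohydrodynamics (MHD) is formally obtained from the Navier--Stokes--Maxwell equations by sending the speed of light to infinity. For large Leray solutions in three dimensions, this limit has been justified only under a hypothesis on the high frequencies of the magnetic field or, in the two-fluid model, under a restriction on the parameters. We remove both conditions. Every sequence of Leray solutions with bounded initial energy has a subsequence converging to a weak solution of MHD, and the limit is a Leray solution if the data converge in $L^2$. The proof uses an ``effective viscous flux'' for the Lorentz force. Radiation which is not damped by Ohm's law must lie on a moving set of small capacity. Testing the flux against Stokeslets carried by the electromagnetic energy, we show that such radiation exerts no force in the limit. No strong convergence of the magnetic field is needed.
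\end{abstract}

\maketitle

\section{Introduction}

An incompressible viscous plasma moving in its own electromagnetic field is governed by the Navier--Stokes--Maxwell equations (see \cite{AIM, GY, M}):
\begin{equation}\label{e1}
\begin{cases}
\partial_t u+\Dv(u\otimes u+\ep^2 j\otimes j)-\nu\D u+\nabla P=j\times B,\\
\ep^2\big(\partial_t j+\Dv(u\otimes j+j\otimes u)-\nu\D j\big)+\sigma^{-1}j+\nabla Q=cE+u\times B,\\
c^{-1}\partial_tE-\Cu B=-j,\qquad c^{-1}\partial_tB+\Cu E=0,\\
\Dv u=\Dv B=0.
\end{cases}
\end{equation}
Here $x\in\R^3$, $u$ is the velocity, $j$ is the current, $E$ and $B$ are the electric and magnetic fields, and $P$, $Q$ are pressures. The viscosity $\nu>0$ and the conductivity $\sigma>0$ are fixed. The parameters are the speed of light $c\ge1$ and the number $\ep\in[0,1]$, which measures the inertia of the current. The second equation is Ohm's law, and the system is closed by one of the two conditions
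\begin{equation}\label{cl}
\textrm{(a)}\quad \Dv j=\Dv E=0,\qquad\qquad \textrm{(b)}\quad \ep=0,\quad Q=0.
\end{equation}
Case (a) with $\ep>0$ is the two-fluid model, in which the two species have velocities $u\pm\ep j$. Case (a) with $\ep=0$ is the one-fluid model with solenoidal Ohm's law, and case (b) is the classical one-fluid model. We prescribe data in $L^2(\R^3)$ which satisfy the divergence constraints,
\begin{equation}\label{IC}
(u,E,B,\ep j)|_{t=0}=(u_0,E_0,B_0,z_0),
\end{equation}
where $z_0=0$ if $\ep=0$. As $c\to\infty$ and $\ep\to0$, one formally finds $j=\Cu B$ and the MHD equations
\begin{equation}\label{mhd}
\begin{cases}
\partial_tu+\Dv(u\otimes u)-\nu\D u+\nabla P=\Cu B\times B,\\
\partial_tB-\sigma^{-1}\D B=\Cu(u\times B),\\
\Dv u=\Dv B=0.
\end{cases}
\end{equation}

For smooth solutions of the corresponding compressible models, this approximation was justified in \cite{KS, JL}. In two dimensions, Masmoudi \cite{M} constructed global solutions of the one-fluid model with fields in $H^s$, $s>0$, and Ars\'enio and Gallagher \cite{AG} proved that they converge to solutions of \eqref{mhd}. In three dimensions, the limit is known for a class of regular axisymmetric solutions \cite{AHH}, and for fields in $H^s$ when $-\D u$ is replaced by $(-\D)^{3/2}u$ \cite{KLN}. Small solutions are studied in \cite{AG, GIM, HIS}. The compactness of the Lorentz force at fixed $c$, in one dimension or with a prescribed velocity, is the subject of the recent papers \cite{Y1, Y2}.

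For general large data in three dimensions, the only available information is the energy inequality
\begin{equation}\label{en}
\begin{split}
&\|(u,E,B,\ep j)(t)\|^2+2\int_0^t\Big(\nu\|\nabla u\|^2+\nu\|\nabla(\ep j)\|^2+\sigma^{-1}\|j\|^2\Big)ds\\
&\qquad\le\|(u_0,E_0,B_0,z_0)\|^2,
\end{split}
\end{equation}
where $\|\cdot\|$ is the norm of $L^2(\R^3)$. The derivation of \eqref{mhd} in this setting was undertaken by Ars\'enio, Ibrahim and Masmoudi \cite{AIM}, whose paper is the closest to ours. They identify the limit of $j\times B$ provided that the very high frequencies of $B$ carry no energy in the limit. For the two-fluid model they can dispense with this hypothesis if $c\to\infty$ is taken before $\ep\to0$, or if $\ep$ tends to zero slowly enough in terms of $c$. The remaining regimes were left open. In particular, the opposite order of limits is recorded as unresolved in \cite[Section 1.1]{KLN}. Our purpose is to prove the limit in all regimes from \eqref{en} alone.

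We need some notation. Let $\EE_0>0$ be an upper bound for the right hand side of \eqref{en}, and let $\PP$ be the Leray projection. Fix a radial function $\psi$ whose Fourier transform is smooth, equals one for $|\xi|\le1$ and vanishes for $|\xi|\ge2$. Let $S_k$ be the convolution with $2^{3k}\psi(2^k\cdot)$, and let $\D_k=S_k-S_{k-1}$. We shall use the normalized electromagnetic energy density, its Newtonian potential, and an associated weight:
\begin{equation}\label{w}
\begin{gathered}
e=\f{|E|^2+|B|^2}{\EE_0},\qquad \Psi(t,x)=\int_{\R^3}\f{e(t,y)}{|x-y|}dy,\\
w=\f{\La}{\La+\Psi},\qquad \La=c^{3/2}.
\end{gathered}
\end{equation}

The obstacle is that both factors of $j\times B$ are bounded only in $L^2$. Ohm's law damps a wave as long as $u\times B$ is small compared with $cE$, and \eqref{en} guarantees this only at frequencies $|\xi|\ll c^2$. Indeed, a packet of diameter $c^{-2}$ can drag the fluid at speed $c$ with bounded dissipation. We do not try to exclude such packets. Instead we test the momentum equation in a way that resembles an argument of Hu and Lin \cite{HL}, who had to control the quadratic stress of an incompressible viscoelastic fluid. Following the compressible theory \cite{H, L}, they subtract from $\nabla u$ the Stokes response to the stress. The difference depends only on the acceleration. They integrate the acceleration against a fundamental solution with a moving pole, so that the time derivative falls on the kernel. For \eqref{e1} the corresponding \textit{effective viscous flux} is
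$$\mathcal{G}=\nu\nabla u-(-\D)^{-1}\nabla\PP(j\times B),$$
and it satisfies
\begin{equation}\label{G}
\Dv\mathcal{G}=\PP\dot u,\qquad \dot u=\partial_tu+\Dv(u\otimes u+\ep^2j\otimes j).
\end{equation}
Our poles are distributed according to $e$, and they move with the Poynting flux. We show that undamped radiation is essentially confined to the set $\{\Psi>\La\}$ because $\La\ll c^2$, and that $\mathcal G$ is negligible there because $\La\gg c$. A force on this set would therefore have to be balanced by the viscous stress. This is impossible, since the set has capacity $O(\La^{-1})$.

We call $(u,E,B,j)$ a \textit{Leray solution} of \eqref{e1}--\eqref{IC} if $(u,E,B,\ep j)$ is weakly continuous from $[0,\infty)$ to $L^2$ and satisfies \eqref{IC}, the inequality \eqref{en} holds for all $t\ge0$, and \eqref{e1}--\eqref{cl} hold in the sense of distributions. An equation which contains a pressure is tested against divergence free fields only. A \textit{weak solution} of \eqref{mhd} is a distributional solution with $(u,B)\in L^\infty(\R^+;L^2)\cap L^2(\R^+;\dot H^1)$ which is weakly continuous in $L^2$. It is a Leray solution if, for all $t\ge0$,
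\begin{equation}\label{enm}
\|(u,B)(t)\|^2+2\int_0^t\big(\nu\|\nabla u\|^2+\sigma^{-1}\|\nabla B\|^2\big)ds\le\|(u_0,B_0)\|^2.
\end{equation}

Our main result is the following.

\begin{Theorem}\label{mt}
Let $c_n\to\infty$ and $0\le\ep_n\to0$ be arbitrary sequences, and let $(u^n,E^n,B^n,j^n)$ be Leray solutions of \eqref{e1}--\eqref{IC} with these parameters. Assume that the data $(u_0^n,E_0^n,B_0^n,z_0^n)$ are bounded in $L^2$ and that $(u_0^n,B_0^n)\rightharpoonup(u_0,B_0)$. Then there is a weak solution $(u,B)$ of \eqref{mhd} with data $(u_0,B_0)$ such that, along a subsequence, $(u^n,B^n)(t)\rightharpoonup(u,B)(t)$ in $L^2$ locally uniformly in $t\ge0$, and
\begin{equation}\label{lim}
j^n\times B^n\to\Cu B\times B\quad\textrm{in}\quad\mathcal D'(\R^+\times\R^3).
\end{equation}
If the data $(u_0^n,E_0^n,B_0^n,z_0^n)$ converge strongly in $L^2$, then $(u,B)$ is a Leray solution of \eqref{mhd}.
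\end{Theorem}

It rests on an estimate for a single solution, which replaces the high frequency hypothesis of \cite{AIM}.

\begin{Theorem}\label{qt}
There is an absolute constant $\theta>0$ such that every Leray solution of \eqref{e1}--\eqref{IC} satisfies
$$\left|\int_0^T\!\!\int_{\R^3}\big(j\times(B-S_kB)\big)\cdot\phi\,dxdt\right|\le M(2^{-k}+\ep)^\theta\big(\|\phi\|_{L^\infty}+\|\nabla_{t,x}\phi\|_{L^\infty}\big)$$
for all $T>0$, all $\phi\in\mathcal D((0,T)\times\R^3;\R^3)$ and all integers $k$ with $1\le2^k\le\sqrt c$. The constant $M$ depends only on $\EE_0$, $T$, $\nu$ and $\sigma$.
\end{Theorem}

\begin{Remark}
For $\ep>0$, Leray solutions exist for all data of finite energy (see \cite{AIM, GISY}). Theorem \ref{mt} is thus an unconditional derivation of \eqref{mhd} from the two-fluid model, globally in time. For $\ep=0$ it applies to any Leray solutions one is given. Their existence for large data in $\R^3$ is a separate question, which we do not settle.
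\end{Remark}

\begin{Remark}
Fix the data, and let $(u^c,B^c)$ be any weak$^*$ limit point in $L^\infty(\R^+;L^2)$ of two-fluid Leray solutions as $\ep\to0$ with $c$ fixed. Then every limit point of $(u^c,B^c)$ as $c\to\infty$ is a Leray solution of \eqref{mhd}. This follows from Theorem \ref{mt} by a diagonal argument, since the weak$^*$ topology is metrizable on bounded sets. The data need not be well prepared: $E_0$ and $z_0$ may be of order one, and they do not appear in \eqref{enm}.
\end{Remark}

That obstacles of small capacity exert no drag is familiar from homogenization \cite{A, CM}, where it is proved by correcting the test functions near the obstacles. In our problem the obstacle has no known shape and moves at speed $c$. The corrector must be divergence free because of the pressure, and bounded because the force is only integrable. We build it by an iteration over the level sets of $\Psi$, using the pointwise positivity of the regularized Stokeslet of \cite{CFM}. This construction is the main new step.

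Section 2 contains the energy estimates and a weighted bound for the magnetic field (Lemma \ref{l2}). In Section 3 we use the effective viscous flux to estimate the Lorentz force in terms of a corrector (Lemma \ref{l4}). The corrector is constructed in Section 4 (Lemma \ref{l5}), and both theorems are proved in Section 5. The letter $C$ denotes absolute constants, and $M$ denotes constants depending only on $\EE_0$, $T$, $\nu$, $\sigma$. We write $\iint$ for the integral over $(0,T)\times\R^3$, and $L^pX$ for $L^p(0,T;X)$. When $\ep=0$, terms with a factor $\ep$ are absent.

\section{Basic Energy Estimates}

In Sections 2--4 we fix $T>0$ and a Leray solution. By \eqref{en},
\begin{equation}\label{21}
\|(u,E,B,\ep j)\|_{L^\infty L^2}+\|(u,\ep j)\|_{L^2H^1}+\|j\|_{L^2L^2}\le M.
\end{equation}
Maxwell's equations have constant coefficients and a source in $L^2L^2$. Mollifying them in $x$, we see that $(E,B)\in C([0,T];L^2)$ and that Poynting's law holds:
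\begin{equation}\label{22}
\partial_te+\Dv\Pi=g,
\end{equation}
where $\Pi=2c\,\EE_0^{-1}E\times B$ and $g=-2c\,\EE_0^{-1}j\cdot E$. Put $a(t)=c\big(1+2\EE_0^{-1/2}\|j(t)\|\big)$. Then $a\ge1$, $\|a\|_{L^2(0,T)}\le Mc$, and, with the convention $0/0=0$,
\begin{equation}\label{23}
\int_{\R^3}e\,dx\le1,\qquad|\Pi|\le ae,\qquad\int_{\R^3}\f{g^2}{e}dx\le a^2.
\end{equation}
For $r\ge0$ we define
$$\Psi(t,x,r)=\int_{\R^3}\f{e(t,y)}{|x-y|+r}dy,\qquad D(t,x,r)=\int_{\R^3}\f{e(t,y)}{(|x-y|+r)^2}dy.$$
Thus $\Psi(t,x,0)=\Psi(t,x)$, and $D=-\partial_r\Psi$ for $r>0$.

\begin{Lemma}\label{l1}
For $r>0$ we have
\begin{equation}\label{24}
\Psi^2\le D\le\Psi/r,\qquad|\nabla_x\Psi|\le D,\qquad|\partial_t\Psi|\le a(D+D^{1/2}).
\end{equation}
The weight $w(t,\cdot)$ belongs to the Muckenhoupt class $A_2$ with an absolute constant, and
\begin{equation}\label{25}
\iint w|u\times B|^2\le M\La.
\end{equation}
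\end{Lemma}

\begin{proof}
The inequality $\Psi^2\le D$ follows from the Cauchy--Schwarz inequality and $\int e\le1$. The next two are immediate. By \eqref{22},
$$\partial_t\Psi=\int_{\R^3}\Big(\Pi\cdot\nabla_y\f1{|x-y|+r}+\f{g}{|x-y|+r}\Big)dy,$$
and \eqref{23} gives the last inequality in \eqref{24}.

The function $w^{-1}=1+\Psi/\La$ is positive and superharmonic in $x$. Its mean over any ball is therefore at most $8$ times its infimum on that ball. This gives the $A_2$ bound.

For smooth $U>0$ and $f\in\mathcal D(\R^3)$, expanding $\int|\nabla f-f\nabla U/U|^2\ge0$ gives the classical Hardy inequality $\int f^2(-\D U)/U\le\|\nabla f\|^2$. We apply it to mollifications of $\La+\Psi$, for which $-\D\Psi=4\pi e$. By Fatou's lemma and density,
$$4\pi\int_{\R^3}\f{e|u|^2}{\La+\Psi}dx\le\|\nabla u\|^2.$$
Since $|B|^2\le\EE_0e$, this implies \eqref{25}.
\end{proof}

We shall use the weighted Littlewood--Paley inequalities (see \cite{K}). Let $\widehat\varphi\in\mathcal D(\R^3\setminus\{0\})$, $\varphi_k=2^{3k}\varphi(2^k\cdot)$ and $w\in A_2$. Then
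\begin{equation}\label{LP}
\begin{split}
\sum_k\int w|\varphi_k*f|^2dx&\le C\int w|f|^2dx,\\
\int w\Big|\sum_k\varphi_k*f_k\Big|^2dx&\le C\sum_k\int w|f_k|^2dx,
\end{split}
\end{equation}
where the constant depends only on $\varphi$ and on a bound for the $A_2$ constant of $w$. The second inequality is dual to the first one for the weight $w^{-1}$.

Fix an integer $k_0$ with $1\le2^{k_0}\le\sqrt c$. Define $k_1\ge k_0$ by $2^{k_1}\le\sqrt c/\ep<2^{k_1+1}$, and split
\begin{equation}\label{26}
B=B^\ell+B^m+B^h,\qquad B^\ell=S_{k_0}B,\qquad B^m=\sum_{k_0<k\le k_1}\D_kB.
\end{equation}
If $\ep=0$, we take $k_1=\infty$ and $B^h=0$. The next lemma is a weighted counterpart of the frequency analysis in \cite{AIM}. Thanks to the weight, it is not limited to frequencies below $c^2$.

\begin{Lemma}\label{l2}
$$\iint w|B^m|^2\le M\big(2^{-k_0}+\ep+c^{-1/6}\big).$$
\end{Lemma}

\begin{proof}
All sums run over $k_0<k\le k_1$. We write $B_k$, $E_k$, $j_k$ for $\D_kB$, $\D_kE$, $\D_kj$, and we fix $\varphi$ as in \eqref{LP} such that $\varphi_k*\D_kf=\D_kf$ for all $f$.

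{\bf Step One:} We smooth the weight at a scale larger than the wavelength. Let
$$L=c^{1/6},\qquad\rho_k=L2^{-k},\qquad w_k(t,x)=\f{\La}{\La+\Psi(t,x,\rho_k)}.$$
Then $w\le w_k\le1$. From \eqref{24}, $D+D^{1/2}\le2D+1$ and $\rho_k\le\La$, we get
\begin{equation}\label{27}
|\nabla w_k|\le2^k/L,\qquad|\partial_tw_k|\le3a\,2^k/L.
\end{equation}
Moreover,
$$\big(|\varphi_k|*|\cdot|^{-1}\big)(x)\le\f{C}{|x|+2^{-k}}\le\f{CL}{|x|+\rho_k},$$
so that $|\varphi_k|*w^{-1}\le CLw_k^{-1}$. If $f=\varphi_k*f$, then
$$|f|^2\le\big(|\varphi_k|*w^{-1}\big)\big(|\varphi_k|*(w|f|^2)\big),$$
and hence $\int w_k|f|^2\le CL\int w|f|^2$. We apply this to $f=\D_k\PP(u\times B)$. Then we use the first inequality in \eqref{LP} for the entries of the kernel of $\D_k\PP$, together with \eqref{25}. The result is
\begin{equation}\label{28}
\sum_k\iint w_k|\D_k\PP(u\times B)|^2\le ML\La=Mc^{5/3}.
\end{equation}

{\bf Step Two:} We introduce the vector potentials
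$$Z_k=(-\D)^{-1}\Cu B_k+\ep^2\PP j_k,\qquad\Cu Z_k=B_k+\ep^2\Cu j_k.$$
By \eqref{21},
\begin{equation}\label{29}
\sup_t\sum_k\|Z_k\|^2+\int_0^T\sum_k4^k\|Z_k\|^2dt\le M.
\end{equation}
Faraday's law gives $\partial_t(-\D)^{-1}\Cu B_k=-c\PP E_k$. When we add Ohm's law, the electric field cancels:
$$\partial_tZ_k=\D_k\PP(u\times B)+R_k,$$
where
$$R_k=\D_k\PP\big(-\sigma^{-1}j+\nu\ep^2\D j-\ep^2\Dv(u\otimes j+j\otimes u)\big).$$
Since $\ep2^k\le\sqrt c$ and $H^1\subset L^4$,
$$\Big(\sum_k\|R_k\|^2\Big)^{1/2}\le M\|j\|+M\sqrt c\,\|\ep j\|_{H^1}\big(1+\|u\|_{H^1}\big).$$
Together with \eqref{21} and \eqref{28}, this yields
\begin{equation}\label{210}
\int_0^T\Big(\sum_k\|w_k\partial_tZ_k\|^2\Big)^{1/2}dt\le Mc^{5/6}.
\end{equation}

{\bf Step Three:} Both $E_k$ and $Z_k$ are absolutely continuous in time with values in $L^2$. We may therefore multiply Amp\`ere's law $\Cu B_k=j_k+c^{-1}\partial_tE_k$ by $w_kZ_k$ and integrate by parts in $x$ and $t$. This gives
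\begin{equation*}
\begin{split}
\iint w_k|B_k|^2&=-\ep^2\iint w_kB_k\cdot\Cu j_k+\iint w_kj_k\cdot Z_k+\f1c\int_{\R^3}w_kE_k\cdot Z_kdx\Big|_0^T\\
&\quad-\iint\Big(B_k\cdot(\nabla w_k\times Z_k)+\f{\partial_tw_k}{c}E_k\cdot Z_k\Big)-\f1c\iint w_kE_k\cdot\partial_tZ_k.
\end{split}
\end{equation*}
Let $I_1,\dots,I_5$ be the sums over $k$ of the absolute values of these five terms. By the Cauchy--Schwarz inequality, \eqref{21} and \eqref{29},
$$I_1\le M\ep,\qquad I_2\le M2^{-k_0},\qquad I_3\le M/c.$$
By \eqref{27} and \eqref{29},
$$I_4\le\f ML\int_0^T\Big(1+\f ac\Big)\Big(\sum_k4^k\|Z_k\|^2\Big)^{1/2}dt\le Mc^{-1/6}.$$
By \eqref{210}, $I_5\le Mc^{-1/6}$. Finally, the second inequality in \eqref{LP} and $w\le w_k$ give $\iint w|B^m|^2\le C\sum_k\iint w_k|B_k|^2$.
\end{proof}

\section{Effective viscous flux and Estimate for the Lorentz force}

Lemma \ref{l2} gives no information where $\Psi\gg\La$. In that region we use \eqref{G}, in the following form. Note that the right hand side does not contain the $L^\infty$ norm of $v$.

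\begin{Lemma}\label{l3}
Let $v\in L^\infty H^1$ be a bounded divergence free field with $\partial_tv\in L^2H^{-1}$, which vanishes for $t$ near $0$ and $T$. Then
$$\left|\iint(j\times B)\cdot v\right|\le M\big(\|\nabla v\|_{L^\infty L^2}+\|\partial_tv\|_{L^2H^{-1}}\big).$$
\end{Lemma}

\begin{proof}
Suppose first that $v\in H^1(0,T;H^3)$. By density, $v$ is an admissible test function in the first equation of \eqref{e1}, that is, in \eqref{G}. The definition of $\mathcal G$ reads
$$\iint(j\times B)\cdot v=\nu\iint\nabla u:\nabla v-\langle\mathcal G,\nabla v\rangle,$$
and \eqref{G} gives
$$\langle\mathcal G,\nabla v\rangle=\int_0^T\langle\partial_tv,u\rangle dt+\iint(u\otimes u+\ep^2j\otimes j):\nabla v.$$
By \eqref{21}, $u$ is bounded in $L^2H^1$ and $u\otimes u+\ep^2j\otimes j$ is bounded in $L^1L^2$. This proves the estimate. In general we mollify $v$ in $x$, which does not increase the right hand side. The left hand side converges by dominated convergence, since $j\times B\in L^1L^1$.
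\end{proof}

Write $\II f=|x|^{-2}*f$. Let $\phi\in\mathcal D((0,T)\times\R^3;\R^3)$ satisfy
\begin{equation}\label{31}
|\phi|\le1,\qquad|\nabla_{t,x}\phi|\le1.
\end{equation}
A \textit{corrector} of $\phi$ with exponent $\alpha\in(0,\f12]$ is a divergence free field $v$ which vanishes for $t$ near $0$ and $T$ and satisfies
\begin{gather}
|\phi-v|\le Cw^\alpha,\qquad\II|\nabla v|\le C\qquad\textrm{almost everywhere},\label{32}\\
\|v\|_{L^\infty H^1}\le C\La^{-1/2},\qquad\|\partial_tv\|_{L^2H^{-1}}\le C\La^{-1}\|a\|_{L^2(0,T)}.\label{33}
\end{gather}
Thus $v$ is bounded and small in $H^1$, but it is close to $\phi$ wherever $\Psi\gg\La$.

\begin{Lemma}\label{l4}
If $\phi$ satisfies \eqref{31} and has a corrector with exponent $\alpha$, then
$$\left|\iint\big(j\times(B-B^\ell)\big)\cdot\phi\right|\le M\big(2^{-k_0}+\ep+c^{-1/6}\big)^\alpha.$$
\end{Lemma}

\begin{proof}
Let $v$ be the corrector and $h=\phi-v$. By \eqref{26}, the integral equals
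\begin{equation*}
\begin{split}
&\iint(j\times B)\cdot v-\iint(j\times B^\ell)\cdot v+\iint(j\times B^m)\cdot h+\iint(j\times B^h)\cdot h\\
&\qquad=J_1+J_2+J_3+J_4.
\end{split}
\end{equation*}
Lemma \ref{l3} and \eqref{33} give
$$|J_1|\le M\big(\La^{-1/2}+c\La^{-1}\big)\le Mc^{-1/2}.$$
The inequalities of Bernstein and Sobolev give
$$|J_2|\le M\|B^\ell\|_{L^\infty L^3}\|v\|_{L^\infty L^6}\le M2^{k_0/2}\La^{-1/2}\le Mc^{-1/2}.$$
By \eqref{32}, H\"older's inequality and Lemma \ref{l2},
\begin{equation*}
\begin{split}
|J_3|&\le M\Big(\iint w^{2\alpha}|B^m|^2\Big)^{1/2}\le M\Big(\iint w|B^m|^2\Big)^{\alpha}\\
&\le M\big(2^{-k_0}+\ep+c^{-1/6}\big)^\alpha.
\end{split}
\end{equation*}

The term $J_4$ is present only if $\ep>0$, and then $j(t)\in H^1$ for almost every $t$. We apply the pointwise inequality $|f|\le C\,\II|\nabla f|$, valid for $f\in W^{1,1}(\R^3)$, to $f=|j|^2$. By Fubini's theorem and \eqref{32},
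$$\int_{\R^3}|\nabla v(x+y)|\,|j(x)|^2dx\le C\big\|\nabla|j|^2\big\|_{L^1}\le C\|j\|\,\|\nabla j\|$$
for every $y\in\R^3$. Since $h$ is bounded and $|\nabla\phi|\le1$, it follows that
$$\int_{\R^3}|h(x+y)-h(x)|^2|j(x)|^2dx\le C|y|\,\|j\|\,\|j\|_{H^1}.$$
Therefore $F=h\times j$ satisfies, by \eqref{21},
$$\int_0^T\|F(\cdot+y)-F\|^2dt\le M\Big(\f{|y|}{\ep}+\f{|y|^2}{\ep^2}\Big).$$
We average this over $y$ against the absolute value of the kernel of $S_{k_1}$. Since $\ep2^{k_1}\ge\sqrt c/2$, we get $\|F-S_{k_1}F\|_{L^2L^2}^2\le Mc^{-1/2}$. Hence
$$|J_4|=\left|\iint B\cdot(F-S_{k_1}F)\right|\le Mc^{-1/4}.$$
As $c^{-1/4}\le c^{-\alpha/6}$, the lemma follows.
\end{proof}

\section{Pointwise bounds for the corrector}

We now construct the corrector. Only \eqref{22} and \eqref{23} are used. The building block is the regularized Stokeslet \cite{CFM},
$$\GG(z,r)=(\D_zR)I-\nabla_z^2R=\f{(|z|^2+2r^2)I+z\otimes z}{R^3},\qquad R=\sqrt{|z|^2+r^2}.$$
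Its columns are divergence free in $z$ for every $r\ge0$. It is symmetric, with eigenvalues between $1/R$ and $2/R$. It is also smooth and homogeneous of degree $-1$ for $(z,r)\ne0$. Consequently,
\begin{equation}\label{41}
\f{I}{|z|+r}\le\GG(z,r)\le\f{3I}{|z|+r},\qquad|\nabla_{z,r}\GG(z,r)|\le\f{C}{(|z|+r)^2}.
\end{equation}

\begin{Lemma}\label{l5}
There is an absolute constant $\alpha\in(0,\f12]$ such that every $\phi$ satisfying \eqref{31} has a corrector with exponent $\alpha$.
\end{Lemma}

\begin{proof}
{\bf Step One: Reductions.}
Let $e^\delta$, $\Pi^\delta$, $g^\delta$ be the convolutions in $x$ of $e$, $\Pi$, $g$ with a nonnegative mollifier. They still satisfy \eqref{22} and \eqref{23}, because $(g^\delta)^2\le(g^2/e)^\delta e^\delta$. The weights $w^\delta$ built from $e^\delta$ converge to $w$ in $L^1_{loc}$. Suppose that for each $\delta$ we find $v^\delta$ which satisfies \eqref{32}--\eqref{33} with $w^\delta$ in place of $w$, and which vanishes at all times when $\phi$ does. Then any weak$^*$ limit point of $v^\delta$ is a corrector. Indeed, all the bounds are preserved by weak lower semicontinuity, once the second bound in \eqref{32} is written as $\iint|\nabla v^\delta|\,\II\zeta\le C\iint\zeta$ for test functions $\zeta\ge0$.

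We fix $\delta$ and drop it from the notation. Next we take $\int_0^ta\,ds$ as a new time variable. This divides $\Pi$ and $g$ by $a$, and it preserves \eqref{31} since $a\ge1$. We may thus assume that \eqref{22}--\eqref{24} hold with $a=1$. In particular $\|g(t)\|_{L^1}\le1$. Because of the mollification, $e$ is Lipschitz, and $e$, $g$, $\Psi$, $\II e$ and $\II|g|$ are bounded. In the new variable we shall prove
\begin{equation}\label{42}
\|\partial_tv\|_{L^\infty H^{-1}}\le C\La^{-1}.
\end{equation}
This gives the second bound in \eqref{33} in the original variable.

{\bf Step Two: Stopping radii.}
Let $K\ge2$ be an absolute constant, to be chosen in Step Three. For $i\ge0$ put
$$\La_i=K^i\La,\qquad r_i(t,x)=\inf\{r>0:\Psi(t,x,r)\le\La_i\},$$
and
$$\Omega_i=\{(t,x):r_i(t,x)>0\}=\{(t,x):\Psi(t,x)>\La_i\}.$$
Then $\Psi(t,x,r_i(t,x))\le\La_i$, with equality on $\Omega_i$. We claim that
\begin{equation}\label{43}
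\begin{gathered}
r_0\le1,\qquad r_{i+1}\le r_i/K,\\
|r_i(t,x)-r_i(t',x')|\le|x-x'|+2|t-t'|.
\end{gathered}
\end{equation}
The first two inequalities follow from $\Psi(t,x,r)\le1/r$ and $\Psi(t,x,r/K)\le K\Psi(t,x,r)$. The Lipschitz bound in $x$ follows from $\Psi(t,x',r+|x-x'|)\le\Psi(t,x,r)$. For the bound in $t$, note that $D>1$ wherever $\Psi>1$. There \eqref{24} gives $|\partial_t\Psi|\le2D=-2\partial_r\Psi$. Hence the locally Lipschitz function $\max\{\Psi,1\}$ is nonincreasing along the lines $\tau\mapsto(t\pm\tau,x,r+2\tau)$. Since $\La_i\ge1$, this proves \eqref{43}.

From now on we often omit the variable $t$. Put $d_i(x,y)=|x-y|+r_i(y)$. By \eqref{43},
\begin{equation}\label{44}
d_i(x,y)\ge r_i(x),\qquad\f12\le\f{d_i(x,y)}{|x-y|+r_i(x)}\le2.
\end{equation}
It follows that
\begin{equation}\label{45}
\int_{\R^3}\f{e(y)}{d_i(x,y)}dy\le2\La_i\ \textrm{ everywhere},\qquad\int_{\R^3}\f{e(y)}{d_i(x,y)}dy\ge\f{\La_i}2\ \textrm{ on }\Omega_i.
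\end{equation}
For $i\ge1$ define
$$\HH_i(x,y)=\GG(x-y,r_i(y))-\GG(x-y,r_{i-1}(y)).$$
This kernel vanishes unless $(t,y)\in\Omega_{i-1}$. The subtraction removes the far field, which is what will make the time derivative small. Integrating $\partial_r\GG$ from $r_i(y)$ to $r_{i-1}(y)$, and using \eqref{41} and \eqref{43}, we find
\begin{equation}\label{46}
|\HH_i|\le\f{Cr_{i-1}(y)}{d_id_{i-1}}\le C\min\Big\{\f1{d_i},\f1{d_i^2}\Big\},\qquad|\nabla_{t,x,y}\HH_i|\le\f C{d_i^2}.
\end{equation}

{\bf Step Three: The iteration.}
Put $h_0=\phi$ and, for $i\ge1$,
$$v_i(x)=\f1{6\La_i}\int_{\R^3}\HH_i(x,y)h_{i-1}(y)e(y)dy,\qquad h_i=h_{i-1}-v_i.$$
Each $v_i$ is divergence free and vanishes at all times when $\phi$ does. Let $q=23/24$. We prove by induction that $h_i$ is bounded and Lipschitz, and that
\begin{equation}\label{47}
|h_i|\le q^i,\qquad r_i|\nabla_{t,x}h_i|\le C_1q^i\qquad\textrm{on}\quad\Omega_i,
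\end{equation}
for a suitable absolute constant $C_1\ge1$. In this step the constants $C$ do not depend on $C_1$ or $K$. For $i=0$, \eqref{47} follows from \eqref{31} and $r_0\le1$.

Assume \eqref{47} for $i-1$, and put $\Theta=\HH_i(x,y)h_{i-1}(y)$. It is locally Lipschitz for $x\ne y$ and vanishes unless $(t,y)\in\Omega_{i-1}$. By \eqref{46},
\begin{gather*}
|\Theta|\le Cq^{i-1}\min\Big\{\f1{d_i},\f1{d_i^2}\Big\},\qquad|\nabla_x\Theta|\le\f{Cq^{i-1}}{d_i^2},\\
|\nabla_{t,y}\Theta|\le Cq^{i-1}\Big(\f1{d_i^2}+\f{C_1}{d_id_{i-1}}\Big).
\end{gather*}
With \eqref{45}, the first two bounds give, at every point,
\begin{equation}\label{48}
|v_i|\le Cq^{i-1},\qquad|v_i|+|\nabla v_i|\le\f{Cq^{i-1}}{\La_i}\int_{\R^3}\f{e(y)}{d_i(x,y)^2}dy.
\end{equation}
The singularities at $y=x$ are integrable, so \eqref{22} gives
\begin{equation}\label{49}
\partial_tv_i=\f1{6\La_i}\int_{\R^3}\big(e\,\partial_t\Theta+\Pi\cdot\nabla_y\Theta+g\,\Theta\big)dy.
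\end{equation}
Since $|\Pi|\le e$, we deduce that
\begin{equation}\label{410}
|\partial_tv_i|\le\f{CC_1q^{i-1}}{\La_i}\,\II(e+|g|).
\end{equation}
In particular, $h_i$ is bounded and Lipschitz.

Now let $(t,x)\in\Omega_i$. By \eqref{44}, \eqref{45} and \eqref{23},
\begin{gather*}
\int\f{e}{d_i^2}dy\le\f{2\La_i}{r_i(x)},\qquad\int\f{e}{d_id_{i-1}}dy\le\f{2\La_i}{Kr_i(x)},\\
\int\f{|g|}{d_i}dy\le\Big(\f{2\La_i}{r_i(x)}\Big)^{1/2}\le\f{2\La_i}{r_i(x)}.
\end{gather*}
We insert these bounds in \eqref{48} and \eqref{49}. By \eqref{43} we also have $r_i|\nabla_{t,x}h_{i-1}|\le C_1q^{i-1}/K$. Therefore
\begin{equation}\label{411}
r_i|\nabla_{t,x}h_i|\le C\Big(1+\f{C_1}K\Big)q^{i-1}\qquad\textrm{on}\quad\Omega_i.
\end{equation}

To bound $h_i$ itself, consider the symmetric matrices
$$A=\f1{6\La_i}\int\GG(x-y,r_i(y))e(y)dy,\qquad A'=\f1{6\La_i}\int\GG(x-y,r_{i-1}(y))e(y)dy.$$
By \eqref{41} and \eqref{45}, on $\Omega_i$ we have
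$$\tfrac1{12}I\le A\le I,\qquad0\le A'\le K^{-1}I.$$
The definition of $h_i$ can be written as
\begin{equation}\label{412}
\begin{split}
h_i(x)&=(I-A+A')h_{i-1}(x)\\
&\quad-\f1{6\La_i}\int\HH_i(x,y)\big(h_{i-1}(y)-h_{i-1}(x)\big)e(y)dy.
\end{split}
\end{equation}
Only points $(t,y)\in\Omega_{i-1}$ contribute to the integral. For these points,
\begin{equation}\label{413}
|h_{i-1}(y)-h_{i-1}(x)|\le6C_1q^{i-1}\f{|x-y|}{|x-y|+r_{i-1}(x)}.
\end{equation}
Indeed, if $|x-y|\le r_{i-1}(x)/2$, then $r_{i-1}\ge r_{i-1}(x)/2$ on the segment from $x$ to $y$, and we use the gradient bound in \eqref{47}. Otherwise the fraction in \eqref{413} is at least $1/3$, and the left hand side is at most $2q^{i-1}$.

Since $|\HH_i|\le C|x-y|^{-1}$, the last term of \eqref{412} is bounded by
$$\f{CC_1q^{i-1}}{\La_i}\Psi(t,x,r_{i-1}(x))=\f{CC_1}Kq^{i-1}.$$
Hence
\begin{equation}\label{414}
|h_i|\le\Big(\f{11}{12}+\f{CC_1}K\Big)q^{i-1}\qquad\textrm{on}\quad\Omega_i.
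\end{equation}
Let $C_0\ge1$ be larger than the constants $C$ in \eqref{411} and \eqref{414}. With $C_1=4C_0$ and $K=24C_0C_1$, these two estimates imply \eqref{47}. The induction is complete.

{\bf Step Four: Summation.}
Since $\Psi$ is bounded, $v_i=0$ for large $i$. We put $v=\sum_{i\ge1}v_i$ and define $\alpha$ by $K^{-\alpha}=q$, so that $0<\alpha<\f12$.

By \eqref{48}, $|v|\le C$. This gives the first bound in \eqref{32} outside $\Omega_0$, where $w\ge\f12$. On $\Omega_i\setminus\Omega_{i+1}$ we have $w\ge\f12K^{-i-1}$, and \eqref{47} and \eqref{48} give
$$|\phi-v|\le|h_i|+\sum_{m>i}|v_m|\le Cq^i\le Cw^\alpha.$$

For the second bound in \eqref{32} we use
$$\int_{\R^3}\f{dx}{(|x-y|+r)^2|x-z|^2}\le\f C{|y-z|+r}.$$
If $|y-z|\ge r$, this follows by dropping $r$ on the left and scaling. If $|y-z|<r$, it follows from $|x-y|+r\ge\f12(|x-z|+r)$. Thus \eqref{48} and \eqref{45} yield
$$\II|\nabla v_i|(z)\le\f{Cq^{i-1}}{\La_i}\int\f{e(y)}{d_i(z,y)}dy\le Cq^{i-1},$$
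and we sum over $i$.

It remains to prove the bounds on the norms. From \eqref{48} and \eqref{410},
$$|v|+|\nabla v|\le C\La^{-1}\II e,\qquad|\partial_tv|\le C\La^{-1}\II(e+|g|).$$
Since $|x|^{-2}\in L^{6/5}+L^2$ and $H^1\subset L^6\cap L^2$, a function dominated by $\II|f|$ has $H^{-1}$ norm at most $C\|f\|_{L^1}$. This proves \eqref{42}, and also $\|v\|_{H^{-1}}\le C\La^{-1}$. Moreover,
$$\|\nabla v\|^2\le\f C\La\int|\nabla v|\,\II e\,dx=\f C\La\int e\,\II|\nabla v|\,dx\le\f C\La.$$
The last two estimates give $\|v\|_{H^1}\le C\La^{-1/2}$.
\end{proof}

\section{Proof of Theorems \ref{mt} and \ref{qt}}

Theorem \ref{qt} follows from Lemmas \ref{l4} and \ref{l5} with $k_0=k$ and $\theta=\alpha/3$, because $c^{-1/6}\le2^{-k/3}$.

We turn to Theorem \ref{mt}. After passing to a subsequence, we may assume that all the solutions satisfy the same condition in \eqref{cl}, and that the $\ep_n$ are either all positive or all zero. Fix $T>0$. By \eqref{21} and the first equation of \eqref{e1}, $\partial_tu^n$ is bounded in $L^2H^{-3}$. The laws of Faraday and Ohm give
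\begin{equation}\label{51}
\begin{split}
\partial_t\big(B^n+\ep_n^2\Cu j^n\big)&=\Cu\big(u^n\times B^n-\sigma^{-1}j^n\big)\\
&\quad+\ep_n^2\Cu\big(\nu\D j^n-\Dv(u^n\otimes j^n+j^n\otimes u^n)\big).
\end{split}
\end{equation}
The right hand side is bounded in $L^2H^{-4}$, and its second line tends to zero in that space. Also $\ep_n^2\Cu j^n\to0$ in $H^{-1}$, uniformly in $t$. By the Arzel\`a--Ascoli theorem, the Aubin--Lions lemma and a diagonal argument, there is a subsequence such that, for every $T$,
\begin{gather*}
(u^n,B^n)(t)\rightharpoonup(u,B)(t)\quad\textrm{in }L^2,\textrm{ uniformly on }[0,T],\\
u^n\to u\quad\textrm{in }L^2(0,T;L^2_{loc}),\qquad(\nabla u^n,j^n)\rightharpoonup(\nabla u,j)\quad\textrm{in }L^2L^2.
\end{gather*}
The limit $(u,B)$ is divergence free and weakly continuous, and it equals $(u_0,B_0)$ at $t=0$. Amp\`ere's law gives $j=\Cu B$. Hence $(u,B)\in L^\infty(\R^+;L^2)\cap L^2(\R^+;\dot H^1)$.

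In the sense of distributions we have
$$u^n\otimes u^n\to u\otimes u,\qquad u^n\times B^n\to u\times B,\qquad\ep_n^2j^n\otimes j^n\to0.$$
The limit of \eqref{51} is therefore the second equation of \eqref{mhd}. The first equation follows from the next lemma.

\begin{Lemma}
The convergence \eqref{lim} holds.
\end{Lemma}

\begin{proof}
Let $\phi\in\mathcal D((0,T)\times\R^3;\R^3)$ satisfy \eqref{31}, and fix $k\ge0$. The functions $S_kB^n$ are uniformly bounded and converge pointwise to $S_kB$. Hence
$$\iint(j^n\times S_kB^n)\cdot\phi\to\iint(j\times S_kB)\cdot\phi.$$
For large $n$ we have $2^k\le\sqrt{c_n}$, and Theorem \ref{qt} gives
$$\limsup_{n\to\infty}\left|\iint(j^n\times B^n-j\times B)\cdot\phi\right|\le M2^{-k\theta}+M\|B-S_kB\|_{L^2L^2}.$$
Now let $k\to\infty$.
\end{proof}

To finish, we show that the energy of $E_0^n$ and $z_0^n$ is lost in an initial layer. This is a modulated energy argument.

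\begin{Lemma}
If $(u_0^n,E_0^n,B_0^n,z_0^n)\to(u_0,E_0,B_0,z_0)$ strongly in $L^2$, then $(u,B)$ satisfies \eqref{enm}.
\end{Lemma}

\begin{proof}
Fix $k$ and $T$. We write $c$, $\ep$ for $c_n$, $\ep_n$, and put $\mathcal L=\sigma^{-1}-\nu\ep^2\D$. Let $(\tilde E,\tilde B,\tilde j)$ solve the linear system
$$c^{-1}\partial_t\tilde E-\Cu\tilde B=-\tilde j,\qquad c^{-1}\partial_t\tilde B+\Cu\tilde E=0,\qquad\ep^2\partial_t\tilde j+\mathcal L\tilde j=c\tilde E,$$
with $(\tilde E,\tilde B,\ep\tilde j)|_{t=0}=(S_kE_0,0,S_kz_0)$. The solution has frequencies in a fixed ball, so spatial derivatives act on it as bounded operators. The constants implied by $O(\cdot)$ below may depend on $k$, but not on $n$. The field $\tilde B$ is divergence free, and so are $\tilde E$ and $\tilde j$ in case (a) of \eqref{cl}. The energy $\tilde\EE=\|(\tilde E,\tilde B,\ep\tilde j)\|^2$ satisfies
\begin{equation}\label{52}
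\tilde\EE(t)+2\int_0^t\langle\mathcal L\tilde j,\tilde j\rangle ds=\tilde\EE(0).
\end{equation}

{\bf Step One:} We show that this solution decays. The equations imply
$$\partial_t\big(\tilde B+\ep^2\Cu\tilde j-c^{-1}\mathcal L\Cu\tilde E\big)=\mathcal L\D\tilde B.$$
By \eqref{52} and Gronwall's inequality, $\|\tilde B\|_{L^\infty L^2}=O(\ep+c^{-1})$. Multiplying the third equation by $\tilde E/c$, we obtain
\begin{equation*}
\begin{split}
\int_0^T\|\tilde E\|^2dt&=\f1c\int_0^T\langle\mathcal L\tilde j,\tilde E\rangle dt+\f{\ep^2}c\langle\tilde j,\tilde E\rangle\Big|_0^T-\ep^2\int_0^T\langle\tilde j,\Cu\tilde B-\tilde j\rangle dt\\
&=O(\ep+c^{-1}).
\end{split}
\end{equation*}
Also $\|\ep\tilde j\|_{L^2L^2}=O(\ep)$. Thus $\int_0^T\tilde\EE\,dt\to0$. Since $\tilde\EE$ is nonincreasing, $\tilde\EE(\tau)\to0$ for every $\tau\in(0,T)$. By \eqref{52},
$$\int_0^T\|\tilde j\|dt=O\big(\sqrt\tau+\tilde\EE(\tau)^{1/2}\big).$$
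Hence $\tilde j\to0$ strongly in $L^1L^2$, and therefore weakly in $L^2L^2$.

{\bf Step Two:} We test the laws of Amp\`ere, Faraday and Ohm in \eqref{e1} against $c\tilde E$, $c\tilde B$ and $\tilde j$. Using the linear system, we get
\begin{equation}\label{53}
\f d{dt}\Big(\langle E^n,\tilde E\rangle+\langle B^n,\tilde B\rangle+\ep^2\langle j^n,\tilde j\rangle\Big)+2\langle j^n,\mathcal L\tilde j\rangle=N,
\end{equation}
where
$$N=\int_{\R^3}\Big((u^n\times B^n)\cdot\tilde j+\ep^2(u^n\otimes j^n+j^n\otimes u^n):\nabla\tilde j\Big)dx.$$
By \eqref{21} and Bernstein's inequality, $N=O(\|\tilde j\|)$. So $N\to0$ in $L^1(0,T)$.

We add \eqref{en} and \eqref{52}, subtract twice the time integral of \eqref{53}, and drop nonnegative terms on the left. This gives
\begin{equation*}
\begin{split}
&\|u^n(t)\|^2+\|(B^n-\tilde B)(t)\|^2+2\int_0^t\big(\nu\|\nabla u^n\|^2+\sigma^{-1}\|j^n-\tilde j\|^2\big)ds\\
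&\quad\le\|(u_0^n,B_0^n)\|^2+\|(E_0^n-S_kE_0,\,z_0^n-S_kz_0)\|^2+2\int_0^T|N|ds.
\end{split}
\end{equation*}
We let $n\to\infty$, using weak lower semicontinuity and $\|j\|=\|\nabla B\|$. Then we let $k\to\infty$, and \eqref{enm} follows.
\end{proof}

This completes the proof of Theorem \ref{mt}.

\end{document}
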